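\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Haus}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Large deviations of nodal volume]{Large deviations and a sharp overcrowding threshold for the nodal volume of Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a large deviation principle for the nodal volume of a class of analytic stationary Gaussian fields in every dimension, and locate the density at which overcrowding becomes superexponentially unlikely. For monochromatic random waves we find the optimal speed of concentration.
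\end{abstract}

\section{Introduction}

Let $F$ be a smooth centred stationary Gaussian field on $\R^d$, $d\geq1$, with spectral measure $\mu$, so that
$$\E F(x)F(y)=\int_{\R^d}e^{2\pi i\langle x-y,\xi\rangle}d\mu(\xi).$$
The density of its zero set in the cube $Q_R=[0,R]^d$ is
$$V_R=V_R(F)=\frac{\Haus^{d-1}(Q_R\cap\{F=0\})}{R^d},$$
and the mean $m=\E V_R$ does not depend on $R$. The large deviation problem asks how unlikely it is for $V_R$ to stay away from $m$. In particular, it asks whether $R^{-d}\log\Prob(V_R>\eta)$ has a limit, and for which $\eta$ the limit is finite.

Most of what is known concerns $d=1$. Basu, Dembo, Feldheim and Zeitouni \cite{BDFZ} proved exponential concentration of the number of zeros for analytic processes under an integrability condition on the covariance, and Nguyen and Zeitouni \cite{NZ} did so for random trigonometric polynomials. For spectrum $[-a,a]$, Feldheim, Feldheim and Priya \cite{FFP} discovered that the decay of $\Prob(V_R>\eta)$ changes from exponential to Gaussian at $\eta=2a$. In the plane, Priya \cite{P} estimated the probability that the nodal length exceeds a large multiple of its mean, and there are moderate deviation results for random spherical harmonics \cite{MRT}. Large deviation principles for the empirical measure of a Gaussian process go back to \cite{DV,BD}, but they do not apply directly, because the number of zeros is neither bounded nor continuous. To our knowledge, the existence of the limit has remained open even for $d=1$, as has the location of the transition for $d\geq2$.

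Here we answer both questions for the standard models with a spectral density. Call an even integrable function $\rho\geq0$, $\rho\not\equiv0$, \emph{admissible} if one of the following holds:
\begin{enumerate}
\item[(a)] $\rho$ is continuous and compactly supported;
\item[(b)] $\rho$ is continuous, strictly positive, and $\rho(\xi)\leq Ce^{-c|\xi|}$;
\item[(c)] $\rho$ is a multiple of the indicator of an origin symmetric convex body.
\end{enumerate}
The Bargmann--Fock field and the process with covariance $1/\cosh x$ are of type (b). The sinc process and its higher dimensional analogues are of type (c).

\begin{thm}\label{main}
Suppose that $\mu$ has an admissible density. There is a convex function $I:\R\to[0,\infty]$, with compact sublevel sets and vanishing only at $m$, such that for every Borel set $B\subset\R$,
$$-\inf_{\operatorname{int}B}I\leq\liminf_{R\to\infty}\frac{\log\Prob(V_R\in B)}{R^d}\leq\limsup_{R\to\infty}\frac{\log\Prob(V_R\in B)}{R^d}\leq-\inf_{\overline B}I.$$
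\end{thm}

For band-limited fields, $I$ becomes infinite at a density given by the mean width $\mathbf W(K)$ of the spectrum. Set $A_d=\frac d2\frac{\omega_d}{\omega_{d-1}}$, where $\omega_d$ is the volume of the unit ball. The remaining definitions are in Section 2.

\begin{thm}\label{sharp}
Let $K$ be an origin symmetric convex body, and suppose that $\mu$ has an admissible density that is positive in the interior of $K$ and zero outside $K$.
\begin{enumerate}
\item If $\eta>A_d\mathbf W(K)$, there are $c,C>0$ such that for all large $R$,
$$e^{-CR^{d+1}}\leq\Prob(V_R>\eta)\leq e^{-cR^{d+1}}.$$
\item If $K$ is a zonoid and $m<\eta<A_d\mathbf W(K)$, then
$$\lim_{R\to\infty}R^{-d}\log\Prob(V_R>\eta)=-I(\eta)\in(-\infty,0).$$
\end{enumerate}
\end{thm}

Balls and cubes are zonoids, and so is every origin symmetric convex body when $d\leq2$. If $\mu$ is uniform on a ball, the transition occurs at $\sqrt{d+2}$ times the mean. We do not identify the threshold when $K$ is not a zonoid.

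Our last result needs no density. It covers Berry's monochromatic random wave, for which $\mu$ is uniform on the unit sphere. There the correct speed is $R^{d-1}$, although we do not prove that a rate function exists.

\begin{thm}\label{waves}
Let $\mu$ be any symmetric probability measure with compact support, and put $S(R)=1/\sup_\xi\mu(B(\xi,1/R))$. For every $\eps>0$ there are $c,C>0$ such that
$$\Prob(|V_R-m|>\eps)\leq Ce^{-cS(R)}\quad\text{for all }R\geq1.$$
If $d\geq2$, $\mu$ is uniform on $\Sph^{d-1}$, and $m<\eta<2\sqrt d$, then there are $c,C>0$ such that for all large $R$,
$$e^{-CR^{d-1}}\leq\Prob(V_R>\eta)\leq e^{-cR^{d-1}}.$$
\end{thm}

The main tool comes from the work of Jaye, Mitkovski and Vempati \cite{JMV} on mobile sampling, where the constant $A_d\mathbf W(K)$ appears. They apply Jensen's formula on long segments, average over the centres, and finish with the Crofton formula. On segments of length $L$, this divides the error term $\log(1/|F|)$ by $L$. For a band-limited Gaussian field the error term has some finite exponential moments but not all of them, and the factor $1/L$ is what makes it negligible at every exponential rate (Proposition \ref{approx}). The products of cosines in Section 4 are also taken from \cite{JMV}. Jensen's formula was applied to one dimensional deviation estimates in \cite{BDFZ,FFP}, and the pairing of stability with Gaussian concentration in Section 5 is due to Nazarov and Sodin \cite{NS}.

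\section{Notation}

Let $\sigma$ be the uniform probability measure on $\Sph^{d-1}$, and let $\omega_0=1$. For an origin symmetric compact convex set $K$, put $h_K(\theta)=\max_{\xi\in K}\langle\xi,\theta\rangle$ and $\mathbf W(K)=2\int h_K\,d\sigma$. A zonotope is a finite sum of segments $[-\xi_j,\xi_j]$, and a zonoid is a Hausdorff limit of zonotopes. Since $A_d\int|\langle\xi,\theta\rangle|d\sigma(\theta)=|\xi|$,
\begin{equation}\label{zon}
A_d\mathbf W\Bigl(\sum_j[-\xi_j,\xi_j]\Bigr)=2\sum_j|\xi_j|.
\end{equation}

Multiplying $\mu$ by a constant does not affect $V_R$, so we take $\mu$ to be a probability measure unless we say otherwise. If $\int e^{4\pi L|\xi|}d\mu<\infty$, then $F$ extends holomorphically to $\{|\operatorname{Im}z|<L\}$. In case (b) we dilate the field so that $\rho(\xi)\leq Ce^{-20\pi|\xi|}$. This only rescales $R$ and $V_R$.

We assume $R\geq2$, and write $Q_R^+=[-1,R+1]^d$, $\Omega=B(0,4dR)$, and
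$$\langle Y\rangle=\frac1{R^d}\int_\Omega\int_{\Sph^{d-1}}Y(x,\theta)\,d\sigma(\theta)\,dx.$$
Constants $c,C$ never depend on $R$.

For a function $\psi\geq0$ on $\R$, the Crofton formula \cite[3.2.26]{F} and Fubini's theorem give
\begin{equation}\label{crofton}
A_d\int_{\R^d}\int_{\Sph^{d-1}}\sum_{\substack{s\in\R:\ F(x+s\theta)=0\\ x+s\theta\in Q_R}}\psi(s)\,d\sigma(\theta)\,dx=R^dV_R\int_\R\psi.
\end{equation}
If $F$ is holomorphic near $\{x+\zeta\theta:|\zeta|\leq L\}$, Jensen's formula gives
\begin{equation}\label{jensen}
\sum_{s\in\R:\,F(x+s\theta)=0}\log_+\frac L{|s|}\leq\frac1{2\pi}\int_0^{2\pi}\log|F(x+Le^{i\varphi}\theta)|\,d\varphi+\log\frac1{|F(x)|}.
\end{equation}
Let $n(x,\theta)$ be the number of $s\in[0,1)$ with $F(x+s\theta)=0$. By \eqref{crofton} and Rice's formula,
\begin{equation}\label{mean}
m=A_d\int\E\,n(0,\theta)\,d\sigma(\theta)=2A_d\int\Bigl(\int\langle\xi,\theta\rangle^2d\mu(\xi)\Bigr)^{1/2}d\sigma(\theta).
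\end{equation}

We shall compare $n$ with a smoothed count of sign changes. Let $1/\lambda$ be a positive integer, $\delta=\lambda^{3/2}$, and $\phi(t)=\max(0,\min(1,t/\delta))$. With $F_k=F(x+k\lambda\theta)$, define
\begin{gather*}
Y(x,\theta)=\sum_{0\leq k<1/\lambda}\bigl[\phi(F_k)\phi(-F_{k+1})+\phi(-F_k)\phi(F_{k+1})\bigr],\\
U_R=U_R(F)=\frac{A_d}{R^d}\int_{Q_R}\int_{\Sph^{d-1}}Y\,d\sigma\,dx.
\end{gather*}
Then $0\leq Y\leq\min(n,1/\lambda)$, and for any continuous $f$ and $g$,
\begin{equation}\label{lip}
|U_R(f)-U_R(g)|\leq C_\lambda\langle|f-g|\rangle.
\end{equation}
Call $(x,\theta)$ \emph{bad} if
$$\min_{0\leq k\leq1/\lambda}|F_k|\leq\delta\qquad\text{or}\qquad\max_{0\leq s\leq1}|\partial_s^2F(x+s\theta)|>\lambda^{-1/2}.$$
Suppose that $(x,\theta)$ is not bad. Two zeros in one interval $[k\lambda,(k+1)\lambda]$, counted with multiplicity, would force $|F_k|\leq\frac12\lambda^2\lambda^{-1/2}<\delta$. Hence each such interval contains at most one zero, which is simple, and $Y=n$.

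This has two consequences. First, the probability of being bad tends to zero with $\lambda$, so $\E U_R$, which does not depend on $R$, tends to $m$ as $\lambda\to0$. Second, \eqref{crofton} with $\psi=\one_{[0,1)}$ shows that for every $T>0$,
\begin{equation}\label{error}
|V_R-U_R|\leq A_d\bigl\langle\one_{Q_R^+}(n-T)_+\bigr\rangle+A_dT\langle\one_{\rm bad}\rangle+\frac{CT}R.
\end{equation}
The last term accounts for the layer $Q_R^+\setminus[1,R-1]^d$, on which both integrands lie between $0$ and $T+(n-T)_+$.

The Cameron--Martin space of $F$ consists of the functions $g(x)=\int u(\xi)e^{2\pi i\langle x,\xi\rangle}d\mu(\xi)$ with $u(-\xi)=\overline{u(\xi)}$, normed by $\|g\|_\mu=\|u\|_{L^2(\mu)}$. If $\mu$ has density $\rho$, then $\|g\|_\mu^2=\int|\widehat g|^2/\rho$. We use three standard facts (see \cite{B}).
\begin{enumerate}
\item[(G1)] $\Prob(F\in\mathcal A)\geq e^{-\|g\|_\mu^2}\,\Prob(F+g\in\mathcal A)^2$. This is the Cameron--Martin formula combined with the Cauchy--Schwarz inequality.
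\item[(G2)] If $\mathcal A=-\mathcal A$, then $\Prob(F-g\in\mathcal A)\geq e^{-\|g\|_\mu^2/2}\,\Prob(F\in\mathcal A)$.
\item[(G3)] If $|X(f+g)-X(f)|\leq\kappa\|g\|_\mu$ for all $f$ and $g$, then $\Prob(|X(F)-\E X(F)|>t)\leq2e^{-t^2/2\kappa^2}$.
\end{enumerate}
When $\mu$ has density $\rho$, we realize $F$ as $k*\mathcal W$, where $\mathcal W$ is white noise and $\widehat k=\sqrt\rho$.

\section{The proof of Theorem \ref{main}}

The theorem rests on the following approximation, in which $\rho$ need not be normalized.

\begin{prop}\label{approx}
Let $\rho$ be admissible and $\eps,M>0$. There is $\lambda_0>0$ such that for each $\lambda\leq\lambda_0$ and all large $R$,
$$\Prob(|V_R-U_R|>\eps)\leq e^{-MR^d}.$$
One $\lambda_0$ serves for any family of admissible densities that are uniformly bounded, supported in a fixed ball, and uniformly bounded below on a fixed ball.
\end{prop}

We shall also need an estimate for quadratic functionals.

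\begin{lem}\label{quad}
Let $k\in L^2(\R^d;\C)$ satisfy $|\widehat k|^2\leq B$ and $\|k\|_2^2\leq B$. Then
$$\E\exp\Bigl(\frac1{4B}\int_\Omega|k*\mathcal W|^2\Bigr)\leq e^{|\Omega|/2}.$$
\end{lem}

\begin{proof}
View $k*\mathcal W$ as a Gaussian vector in the real Hilbert space $L^2(\Omega;\C)$. The eigenvalues $\nu_i$ of its covariance are at most $B$, and their sum is at most $B|\Omega|$. The expectation equals $\prod(1-\nu_i/2B)^{-1/2}\leq\exp(\sum\nu_i/2B)$.
\end{proof}

We first deduce the theorem, by the subadditivity method of Ruelle and Lanford, and prove the proposition afterwards.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\overline p(\eta,r)$ and $\underline p(\eta,r)$ be the upper and lower limits of $R^{-d}\log\Prob(|V_R-\eta|<r)$ as $R\to\infty$. We claim that for $r>0$ and $\eta=(\eta_1+\eta_2)/2$,
\begin{equation}\label{subadd}
\underline p(\eta,23r)\geq\tfrac12\bigl(\overline p(\eta_1,r)+\overline p(\eta_2,r)\bigr).
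\end{equation}
We may assume that $p_i=\overline p(\eta_i,r)$ is finite for $i=1,2$. Fix $M>|p_1|+|p_2|+2$.

\emph{Continuous densities.} Here we prove \eqref{subadd} with $4r$ in place of $23r$. Choose $\lambda$ by Proposition \ref{approx}, with $r/2$ and $M+1$ as parameters. Since $\sqrt\rho$ is continuous, square integrable, and vanishes at infinity, there is a real $k'\in C_c^\infty$ for which $\sup|\widehat k-\widehat{k'}|$ and $\|k-k'\|_2$ are as small as we please. (Approximate $\sqrt\rho$ by an even function in $C_c^\infty$, and truncate its inverse transform.) Put $U_R'=U_R(k'*\mathcal W)$. By \eqref{lip} and Lemma \ref{quad} applied to $k-k'$, we can choose $k'$ so that
\begin{equation}\label{finite}
\Prob(|V_R-U_R'|>r)\leq e^{-MR^d}\quad\text{for all large }R.
\end{equation}
The variable $U_R'$ is the average over $Q_R$ of a bounded stationary field with a finite range of dependence, say $r_0$.

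Let $0<\tau<1$. By \eqref{finite}, there are arbitrarily large $R_1$ and $R_2$ with
$$\Prob(|U_{R_i}'-\eta_i|<2r)\geq e^{(p_i-\tau)R_i^d}.$$
Cut $Q_R$ into two equal boxes. Pack the $i$th box with translates of $Q_{R_i}$, keeping all the cubes more than $r_0$ apart. If $R_1$ and $R_2$ are large, and $R$ is much larger, the uncovered fraction of each box is as small as we wish. The averages over the cubes are independent, so
$$\Prob(|U_R'-\eta|<3r)\geq\exp\Bigl(\Bigl(\frac{p_1+p_2}2-\tau\Bigr)R^d\Bigr)$$
for all large $R$. Now apply \eqref{finite} again and let $\tau\to0$.

\emph{Indicator densities.} Let $\rho=\one_K$ and $1<\kappa<2$. Choose an even continuous $\rho_-$ with $\one_{K/\kappa}\leq\rho_-\leq\one_K$, and put $\rho_+(\xi)=\rho_-(\xi/\kappa)$. Then $\rho_-\leq\rho\leq\rho_+$. We mark the corresponding fields and limits with $\pm$. Proposition \ref{approx}, with $\eps=r$, provides one $\lambda$ for all three fields and all $\kappa$.

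Let $(F',F'')$ be either $(F_-,F)$ or $(F,F_+)$. We may realize $F''$ as $F'+G$, where $G$ is independent of $F'$ and has variance at most $|\kappa K\setminus\kappa^{-1}K|$. Take $\kappa$ close to $1$. By \eqref{lip} and Markov's inequality, conditionally on $F'$ we have $|U_R(F'')-U_R(F')|\leq r$ with probability at least $1/2$. Therefore, for all $y\in\R$, $t>0$ and large $R$,
\begin{equation}\label{compare}
\Prob(|V_R(F')-y|<t)\leq2\,\Prob(|V_R(F'')-y|<t+3r)+3e^{-MR^d}.
\end{equation}
Also, $F_+$ has the law of $\kappa^{d/2}F_-(\kappa\,\cdot)$, so $V_R(F_+)$ has the law of $\kappa V_{\kappa R}(F_-)$. Taking $\kappa$ so that $|\eta_i|(\kappa-1)\leq r$ as well, we obtain
$$p_i\leq\overline p_+(\eta_i,4r)=\kappa^d\,\overline p_-(\eta_i/\kappa,4r/\kappa)\leq\overline p_-(\eta_i,5r).$$
The continuous case gives $\underline p_-(\eta,20r)\geq(p_1+p_2)/2$, and \eqref{compare} then gives \eqref{subadd}.

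\emph{Conclusion.} Taking $\eta_1=\eta_2$ in \eqref{subadd} shows that
$$I(\eta):=-\lim_{r\to0}\overline p(\eta,r)=-\lim_{r\to0}\underline p(\eta,r).$$
This identity implies the weak large deviation principle with the lower semicontinuous rate $I$ \cite[Theorem 4.1.11]{DZ}. By \eqref{subadd}, $I$ is midpoint convex, and hence convex. Since $U_R\leq A_d/\lambda$, Proposition \ref{approx} shows that $V_R$ is exponentially tight. The full principle follows, and $I$ has compact sublevel sets \cite[Lemma 1.2.18]{DZ}.

Finally, given $\eps>0$, take $\lambda$ so small that $|\E U_R-m|\leq\eps$ and Proposition \ref{approx} applies with $M=1$. As $\rho$ is bounded, $\|g\|_2\leq C\|g\|_\mu$. Thus \eqref{lip} allows us to apply (G3) to $U_R$ with constant $C_\lambda R^{-d/2}$, and $\Prob(|V_R-m|>3\eps)\leq e^{-cR^d}$ for large $R$. So $I>0$ away from $m$. The infimum of $I$ is zero and is attained, so $I(m)=0$.
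\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
We estimate the first two terms on the right of \eqref{error}.

\emph{Step 1: separated points.} There are $a,c_a>0$ such that, for every finite $a$-separated set $\{x_i\}$, the covariance matrix of $(F(x_i))$ is at least $c_a\mathrm{Id}$. Indeed, suppose $\rho\geq c_0$ on $B(\xi_0,r)$, and fix a nonzero smooth $0\leq\chi\leq1$ supported in the unit ball. For real $\alpha_i$,
\begin{align*}
\E\Bigl|\sum_i\alpha_iF(x_i)\Bigr|^2&\geq c_0\int\Bigl|\sum_i\alpha_ie^{2\pi i\langle x_i,\xi\rangle}\Bigr|^2\chi\Bigl(\frac{\xi-\xi_0}r\Bigr)d\xi\\
&\geq c_0r^d\Bigl(\widehat\chi(0)-\max_i\sum_{j\neq i}|\widehat\chi(r(x_i-x_j))|\Bigr)\sum_i\alpha_i^2.
\end{align*}
The bracket is at least $\widehat\chi(0)/2$ once $ar$ is large. In case (b) the radius $r$ is arbitrary, so every $a>0$ is allowed.

It follows that $(F(x_i))$ is the sum of a vector of independent $N(0,c_a)$ variables and an independent vector. Conditioning on the latter shows that, for $J$ points and $\tau>0$,
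\begin{equation}\label{small}
\begin{gathered}
\Prob\bigl(\max_i|F(x_i)|\leq\tau\bigr)\leq(C_a\tau)^J,\\
\E\prod_i\max\Bigl(1,\frac\tau{|F(x_i)|}\Bigr)^{1/2}\leq(1+C_a\tau)^J.
\end{gathered}
\end{equation}
An integral over $\Omega$ is $a^d$ times the average, over $u\in[0,a)^d$, of the corresponding sum over $\Omega\cap(u+a\Z^d)$. By convexity of the exponential, \eqref{small} gives, for $R\geq a$,
\begin{equation}\label{logmoment}
\E\exp\Bigl(\frac{R^d}{2a^d}\Bigl\langle\log_+\frac\tau{|F|}\Bigr\rangle\Bigr)\leq\exp(C_a\tau R^d).
\end{equation}

\emph{Step 2: segments with many zeros.} Let $\ell$ be a positive integer, with $\ell=1$ in case (b), and put
$$H(x,\theta)=\frac1{2\pi}\int_0^{2\pi}|F(x+2\ell e^{i\varphi}\theta)|^2d\varphi.$$
For $|w|\leq2\ell$ we have $F(\cdot+w)=k_w*\mathcal W$ with $|\widehat{k_w}|^2\leq\rho\,e^{8\pi\ell|\xi|}$. By Lemma \ref{quad} and convexity, there is $B$, depending on $\ell$ and $M$, such that
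\begin{equation}\label{Hbound}
\Prob(\langle H\rangle>B)\leq e^{-(M+1)R^d}.
\end{equation}
Apply \eqref{jensen} with $L=2\ell$. Each zero with $0\leq s<\ell$ contributes more than $1/2$, so
$$\sum_{j=0}^{\ell-1}n(x+j\theta,\theta)\leq\log H(x,\theta)+2\log\frac1{|F(x)|}.$$
Since $\sum_j(n_j-T)_+\leq(\sum_jn_j-T)_+$ for nonnegative $n_j$, this implies
$$\sum_{j=0}^{\ell-1}\bigl(n(x+j\theta,\theta)-T\bigr)_+\leq e^{-T/2}H(x,\theta)+2\log_+\frac{e^{-T/4}}{|F(x)|}.$$
Now integrate over the centre $x\in\Omega$ and over $\theta$. For large $R$, each of the $\ell$ terms on the left covers all of $Q_R^+$. Hence
\begin{equation}\label{gain}
\bigl\langle\one_{Q_R^+}(n-T)_+\bigr\rangle\leq e^{-T/2}\langle H\rangle+\frac2\ell\Bigl\langle\log_+\frac{e^{-T/4}}{|F|}\Bigr\rangle.
\end{equation}
Let $\eps'>0$. By \eqref{logmoment}, the last term exceeds $\eps'$ with probability at most
$$\exp\Bigl(\Bigl(C_ae^{-T/4}-\frac{\eps'\ell}{4a^d}\Bigr)R^d\Bigr).$$
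Arrange that $\eps'\ell/4a^d\geq M+2$. In cases (a) and (c) we do this by taking $\ell$ large, and in case (b) by taking $a$ small. Then choose $T$ with $C_ae^{-T/4}\leq1$ and $Be^{-T/2}\leq\eps'$. The left side of \eqref{gain} is now at most $2\eps'$ outside an event of probability $2e^{-(M+1)R^d}$.

\emph{Step 3: bad segments.} Let $v(x,\theta)$ be the indicator of the event $\min_k|F_k|\leq\delta$. The Cauchy estimates give $|\partial_s^2F(x+s\theta)|^2\leq CH(x,\theta)$ for $0\leq s\leq1$, so
$$\one_{\rm bad}\leq v+C\lambda H.$$
Fix $\theta$ and any $J$ points of a translate of $(a+2)\Z^d$. If we pick one point on each of the corresponding unit segments, we obtain an $a$-separated set. By \eqref{small} and a union bound, the probability that $v=1$ at all $J$ points is at most $(C_a\delta(1+1/\lambda))^J\leq(C\sqrt\lambda)^J$. For $t>0$, expand the product $\prod(1+e^tv)$ over the lattice points in $\Omega$, and average over the translate and over $\theta$ as in Step 1. This yields
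$$\E\exp\bigl(t(a+2)^{-d}R^d\langle v\rangle\bigr)\leq\exp\bigl(Ce^t\sqrt\lambda\,R^d\bigr).$$
Take $t$ large and then $\lambda_0$ small. Together with \eqref{Hbound}, this shows that for $\lambda\leq\lambda_0$ we have $T\langle\one_{\rm bad}\rangle\leq\eps'$ outside an event of probability $2e^{-(M+1)R^d}$.

The proposition follows from \eqref{error} with $\eps'=\eps/4A_d$. In the compactly supported case, the choices above used only the bounds on $\rho$ listed in its statement.
\end{proof}

\section{The sharp threshold}

\subsection{The general construction}
We can force a prescribed zero density by shifting $F$ towards a product of cosines.

\begin{prop}\label{cosines}
Let $\mu$ have compact support. Let $\xi_1,\dots,\xi_J$ be nonzero and pairwise nonparallel, let $\Xi=\{\pm\xi_1\pm\dots\pm\xi_J\}$, and let $\eta<2\sum_j|\xi_j|$. There are $c,C>0$ such that for all large $R$,
$$\Prob(V_R>\eta)\geq\frac14\exp\Bigl(-\frac C{\min_{\xi\in\Xi}\mu(B(\xi,c/R))}\Bigr).$$
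\end{prop}

\begin{proof}
The zero set of $f(x)=\prod_j\cos2\pi\langle\xi_j,x\rangle$ consists of $J$ families of equally spaced hyperplanes, and its density is $2\sum|\xi_j|$. Let $Z_t$ be the set of points of $Q_R$ that lie on one of these hyperplanes and are at distance at least $t$ from all the others and from $\partial Q_R$. Since the families are not parallel, we can fix $t>0$ and $\eta'>\eta$ so that $\Haus^{d-1}(Z_t)\geq\eta'R^d$ for all large $R$.

Consider the normal segments of length $2t/3$ centred at the points of $Z_t$. They are pairwise disjoint. At the two ends of each, $f$ has opposite signs and modulus at least $3\tau$, where $\tau>0$ does not depend on $R$.

The function $f$ is a convex combination of the exponentials $e^{2\pi i\langle x,\xi\rangle}$, $\xi\in\Xi$. Replace each of them by its $\mu$-average over $B(\xi,c/R)$; if one of these balls has measure zero, there is nothing to prove. The resulting function $g$ is real, and
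$$\|g\|_\mu^2\leq\max_{\xi\in\Xi}\mu(B(\xi,c/R))^{-1}.$$
For small $c$ we have $|g-f|\leq\tau$ on $Q_R$.

If $|F|<A\tau$ at both ends of a segment, then $F+Ag$ vanishes on it. The points of $Z_t$ where this condition fails have expected measure at most $CR^d\,\Prob(|F(0)|\geq A\tau)$. For a large constant $A$, their measure is therefore less than $(\eta'-\eta)R^d$ with probability at least $1/2$. Orthogonal projection onto a hyperplane does not increase $\Haus^{d-1}$, so $\Prob(V_R(F+Ag)>\eta)\geq1/2$. Now apply (G1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(2)]
Let $\eta<A_d\mathbf W(K)$. By \eqref{zon}, the interior of $K$ contains a zonotope $\sum[-\xi_j,\xi_j]$ with $2\sum|\xi_j|>\eta$. After merging parallel segments we may apply Proposition \ref{cosines}. The density is bounded below near $\Xi$, so $\Prob(V_R>\eta)\geq e^{-CR^d}$. By Theorem \ref{main}, $I$ is finite at some point of $[\eta,\infty)$. As $I$ is convex and vanishes only at $m$, it is finite, positive, increasing and continuous on $(m,A_d\mathbf W(K))$. The upper and lower bounds of Theorem \ref{main} for $B=(\eta,\infty)$ therefore agree.
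\end{proof}

\subsection{Above the threshold}

\begin{proof}[Proof of Theorem \ref{sharp}(1)]
For the upper bound, let $0<\eps<1$, $L=\eps R$ and $Q'=[-L,R+L]^d$. Set
$$G(x,\theta,\varphi)=F(x+Le^{i\varphi}\theta)\,e^{-2\pi Lh_K(\theta)|\sin\varphi|}.$$
This is a complex valued Gaussian variable with $\E|G|^2\leq1$. If $\Gamma$ is the average of $|G|^2$ over $Q'\times\Sph^{d-1}\times[0,2\pi]$, then $\E e^{\Gamma/4}\leq C$ by convexity. The right side of \eqref{jensen} equals
$$4Lh_K(\theta)+\frac1{2\pi}\int_0^{2\pi}\log|G|\,d\varphi+\log\frac1{|F(x)|}.$$
Use \eqref{crofton} with $\psi(s)=\log_+(L/|s|)$, whose integral is $2L$. Only centres $x\in Q'$ contribute, and concavity of the logarithm gives
$$V_R\leq(1+2\eps)^d\Bigl(A_d\mathbf W(K)+\frac{A_d}{4\eps R}\log\Gamma\Bigr)+\frac{A_d}{2\eps R}\Bigl\langle\log_+\frac1{|F|}\Bigr\rangle.$$
Fix $\eps$ with $(1+2\eps)^dA_d\mathbf W(K)<\eta$. Then $V_R>\eta$ forces $\log\Gamma\geq cR$ or $\langle\log_+(1/|F|)\rangle\geq cR$. The first event has probability at most $C\exp(-e^{cR}/4)$. By \eqref{logmoment}, the second has probability at most $\exp(CR^d-c'R^{d+1})$.

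For the lower bound, let $q=\lceil\eta R\rceil+1$ and
$$g(x)=\prod_{j=1}^q\Bigl(\frac{x_1}R-\frac{j-1/2}q\Bigr)\prod_{l=1}^d\Bigl(\frac{\sin(\alpha x_l/R)}{\alpha x_l/R}\Bigr)^{q+1}.$$
Here $\alpha\in(0,1)$ is a constant, so small that $\widehat g$ is supported in a fixed ball about the origin on which $\rho$ is bounded below. We have
$$|g(x)|\leq(2/\alpha)^{d(q+1)}\prod_l(1+|x_l|/R)^{-1},$$
so $\|g\|_\mu\leq e^{CR}$. On the slices $Q_R\cap\{x_1=jR/q\}$, $j=0,\dots,q$, the sign of $g$ alternates. On these slices the first product has modulus at least $(2q)^{-q}j!\,(q-j)!\geq(4e)^{-q}$, and the second is at least $(\sin1)^{d(q+1)}$. Hence $g_0=g/\|g\|_\mu$ has modulus at least $e^{-C_1R}$ there.

If $\sup_{Q_R}|F-g_0|<e^{-C_1R}$, then $F$ vanishes on every segment parallel to the $x_1$-axis that joins consecutive slices, and so $V_R\geq q/R>\eta$. By (G2), it remains to show that
$$\Prob\Bigl(\sup_{Q_R}|F|<e^{-C_1R}\Bigr)\geq e^{-CR^{d+1}}.$$

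Let $K\subset B(0,b)$ and $C_2=C_1+4\pi bd+1$. By Taylor's formula, this event occurs if $|\partial^\gamma F(0)|\leq e^{-C_2R}(4\pi b)^{|\gamma|}$ for every multi-index $\gamma$. The variance of $\partial^\gamma F(0)$ is at most $(2\pi b)^{2|\gamma|}$. \v Sid\'ak's inequality \cite{S} says that jointly Gaussian centred variables $X_i$ satisfy $\Prob(|X_i|\leq t_i\text{ for all }i)\geq\prod\Prob(|X_i|\leq t_i)$. So the probability is at least
$$\prod_\gamma\Prob\bigl(|F(0)|\leq2^{|\gamma|}e^{-C_2R}\bigr).$$
There are $O(R^d)$ factors with $|\gamma|\leq2C_2R$, each at least $ce^{-C_2R}$. For the others, $2^{|\gamma|}e^{-C_2R}\geq(2/\sqrt e)^{|\gamma|}$, and their product is bounded below by a positive constant.
\end{proof}

\section{The proof of Theorem \ref{waves}}

Estimate \eqref{logmoment} is not available for singular $\mu$. We replace it by a deterministic bound on the zeros in the region where $F$ is small. Since $S(R)\leq CR^d$, we may assume that $R$ is large.

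Suppose that $\mu$ is supported in $B(0,b)$, and let $\beta=2\pi b+1$. For entire $f$, put
$$\Lambda_f(x)^2=\int_{\C^d}|f(x+w)|^2e^{-2\beta|w|}dw,\qquad\|f\|_*=\langle\Lambda_f^2\rangle^{1/2}.$$
Then $\E\|F\|_*^2\leq C$ and $\Lambda_f(x')\leq e^{\beta|x-x'|}\Lambda_f(x)$. The submean inequality gives
\begin{equation}\label{growth}
|f(x+w)|\leq C_0e^{\beta|w|}\Lambda_f(x),\qquad w\in\C^d.
\end{equation}
Define $N(x)=\log(C_0\Lambda_F(x)/|F(x)|)\geq0$. By \eqref{jensen} with $L=2t$,
\begin{equation}\label{count}
\operatorname{card}\{|s|\leq t:F(x+s\theta)=0\}\leq2N(x)+4\beta t.
\end{equation}

\begin{lem}\label{deep}
Let $1\leq T\leq R$ and $E=\{N>T\}$. If $\Omega\not\subset E$, then
$$\bigl\langle\one_{Q_R^+\cap E}\,n\bigr\rangle\leq CT\langle\one_E\rangle+C\langle\one_E\rangle^{1/2}.$$
\end{lem}

\begin{proof}
Pick $x_0\in\Omega\setminus E$. By \eqref{growth}, $|F(x_0+w)|\leq|F(x_0)|e^{CR}$ for $|w|\leq50dR$. Apply Cartan's minimum modulus estimate \cite[Chapter I, Theorem 11]{L} on a line through $x_0$. It shows that the set of $|s|\leq8dR$ for which $|F(x_0+s\theta)|<|F(x_0)|e^{-tR}$ has length at most $CRe^{-ct}$, for every $t>0$. Also $N(x)\leq CR+\log|F(x_0)/F(x)|$ on $\Omega$. Integrating in polar coordinates gives $\langle N^2\rangle\leq CR^2$.

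Fix $\theta$, and let $\gamma$ be a chord of $\Omega$ parallel to $\theta$ that meets $Q_R^+$. Its length is between $R$ and $8dR$.

Suppose that $\gamma\not\subset E$. Each component of the relatively open set $\gamma\cap E$ has an endpoint at which $N\leq T$. If the component has length $t$, then \eqref{count} shows that there are at most $C(T+t+1)$ zeros on the line within distance $t+1$ of that endpoint. Each zero contributes at most $\min(t,1)$ to the integral of $n(\cdot,\theta)$ over the component. This integral is therefore at most $CTt$.

Suppose instead that $\gamma\subset E$. Then \eqref{count} gives $\int_\gamma n\leq C(N(x)+R)$ for every $x\in\gamma$. Averaging over $x$, we get $\int_\gamma n\leq CR^{-1}\int_\gamma(N+R)$.

Integrating over all chords and directions, we obtain
$$\bigl\langle\one_{Q_R^+\cap E}\,n\bigr\rangle\leq CT\langle\one_E\rangle+CR^{-1}\langle\one_EN\rangle.$$
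The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{waves}]
Let $g(x)=\int u(\xi)e^{2\pi i\langle x,\xi\rangle}d\mu(\xi)$. Fix a Schwartz function $\chi$ with $|\chi|\geq1$ on $B(0,4d)$ and with $\widehat\chi$ supported in $B(0,1)$. By the Cauchy--Schwarz inequality, the Fourier transform of $\chi(\cdot/R)g$ at $\zeta$ has squared modulus at most
$$\frac{CR^{2d}}{S(R)}\int_{B(\pm\zeta,1/R)}|u|^2d\mu,$$
with the sign fixed by the convention for the transform. Plancherel's theorem gives $\langle|g|^2\rangle\leq C\|u\|_{L^2(\mu)}^2/S(R)$. Applying this to the translates $g(\cdot+w)$, we find that
$$\|g\|_*\leq CS(R)^{-1/2}\|g\|_\mu.$$
By (G3), a functional that is Lipschitz for $\|\cdot\|_*$, uniformly in $R$, lies within any fixed distance of its mean outside an event of probability $2e^{-cS(R)}$. We use this for $\|F\|_*$, for $U_R$, and for the averages $\langle\psi_t(F(x+s\theta))\rangle$ with $0\leq s\leq1$. Here $\psi_t$ is a Lipschitz function with $\one_{[-t,t]}\leq\psi_t\leq\one_{[-2t,2t]}$, so that these averages have mean at most $Ct$. The required Lipschitz bounds follow from \eqref{lip} and \eqref{growth}.

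Fix $T\geq1$ and $\lambda$. We have
\begin{gather*}
\one_E\leq\psi_{e^{-T/2}}(F)+C_0^2e^{-T}\Lambda_F^2,\\
\one_{\rm bad}\leq\sum_{0\leq k\leq1/\lambda}\psi_\delta(F_k)+C\lambda\Lambda_F^2.
\end{gather*}
Hence, outside an event of probability $C'e^{-c'S(R)}$,
$$\langle\one_E\rangle\leq Ce^{-T/2},\qquad\langle\one_{\rm bad}\rangle\leq C\sqrt\lambda,\qquad|U_R-\E U_R|\leq\eps/4.$$
The constants $c'$ and $C'$ depend on $T$, $\lambda$ and $\eps$, but $C$ does not. For large $T$, the first bound ensures that $\Omega\not\subset E$. Outside $E$, \eqref{count} gives $n\leq T':=2T+4\beta$. So \eqref{error}, with $T'$ in place of $T$, and Lemma \ref{deep} show that
$$|V_R-U_R|\leq C\bigl(Te^{-T/4}+T\sqrt\lambda+T/R\bigr).$$
Choose $T$ large. Then choose $\lambda$ small, so that also $|\E U_R-m|\leq\eps/4$. For large $R$ we obtain $|V_R-m|\leq\eps$, which proves the first assertion.

Now let $\mu$ be uniform on $\Sph^{d-1}$, $d\geq2$. Then $S(R)$ is comparable to $R^{d-1}$, which gives the upper bound. For the lower bound, apply Proposition \ref{cosines} with $\xi_j=e_j/\sqrt d$, $j=1,\dots,d$. The set $\Xi$ lies on the unit sphere, $2\sum|\xi_j|=2\sqrt d$, and $\mu(B(\xi,c/R))\geq c'R^{1-d}$ for $\xi\in\Xi$. The range of $\eta$ is nonempty, because \eqref{mean} gives $m=\sqrt d\,\omega_d/\omega_{d-1}<2\sqrt d$.
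\end{proof}

\end{document}
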